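\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title[Non-transferable polynomial progressions]{Quasi-polynomial bounds for non-transferable polynomial progressions over $\Z/N\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quasi-polynomial bounds in the polynomial Szemer\'edi theorem over $\Z/N\Z$ for every progression with $r$ independent linear relations, provided that the matrix of these relations has $2r+1$ columns in general position. Nothing is assumed about relations of higher degree. The result covers every progression with at most one linear relation, such as $x,x+y,x+2y,x+y^2$, whose count is not approximated by that of its linear model. Together with the recent quasi-polynomial bounds in Szemer\'edi's theorem, it gives the density bound $\exp(-\log^cN)$ for all four-term polynomial progressions.
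\end{abstract}
\maketitle

\section{Introduction}

Let $N$ be prime. Leng \cite{Len23} proved that a subset of $\Z/N\Z$ avoiding $x,x+P(y),x+Q(y),x+P(y)+Q(y)$, with $P$ and $Q$ linearly independent, has density $O(\exp(-\log^cN))$. He did so by showing that this configuration is as frequent as the linear configuration $x,x+y,x+z,x+y+z$. Comparisons of the same kind underlie the results of Bourgain and Chang \cite{BC17} and Peluse \cite{Pel19} on linearly independent polynomials, those of Kuca \cite{Kuc21a}, and those of Altman and Sawhney \cite{AS25} on what they call \emph{transferable} progressions.

Such a comparison can be false. The terms of
\begin{equation}\label{model}
x,\quad x+y,\quad x+2y,\quad x+y^2
\end{equation}
satisfy $x^2-2(x+y)^2+(x+2y)^2=2(x+y^2)-2x$, and this relation is lost when $y^2$ is replaced by a free variable. Kuca \cite{Kuc21b} determined the true complexity of \eqref{model} qualitatively. Bychawski, G\l owacki and Spyrydonov \cite{BGS26} single it out as a basic non-transferable pattern beyond the reach of existing methods in the integers. Even over $\Z/N\Z$ we know of no earlier reasonable density bound for it. Here we obtain quasi-polynomial bounds for \eqref{model} and for a large class of progressions containing it.

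\subsection{Main results}
A \emph{progression} is a tuple $\mathbf P=(P_0,\dots,P_k)$ of distinct integer polynomials with zero constant terms. Its terms are $z_i=x+P_i(y)$. The vectors $a\in\mathbb Q^{k+1}$ with $\sum_ia_iz_i=0$ form a space of some dimension $r$. Writing a basis of this space in rows gives the $r\times(k+1)$ \emph{relation matrix}.

\begin{definition}
A progression is \emph{of Roth type} if its relation matrix has $2r+1$ columns, any $r$ of which are linearly independent. We fix such columns and call their indices \emph{distinguished}.
\end{definition}

The name refers to Roth's work \cite{Rot54} on $r$ linear equations in at least $2r+1$ variables. A nonzero linear relation involves at least three terms, so every progression with $r\le1$ is of Roth type.

\begin{theorem}\label{main}
Let $\mathbf P$ be of Roth type. There is $C=C(\mathbf P)$ with the following property. If $A\subseteq\Z/N\Z$ has density $\delta>0$ and $N\ge\exp(C\log^C(2/\delta))$ is prime, then
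\[
\E_{x,y}\prod_{i=0}^k1_A(x+P_i(y))\ge\exp(-C\log^C(2/\delta)).
\]
In particular, if $A$ contains no instance of $\mathbf P$ with distinct terms, then $\delta\ll_{\mathbf P}\exp(-\log^{c}N)$ for some $c=c(\mathbf P)>0$.
\end{theorem}

By Behrend's construction \cite{Beh46}, the bound for \eqref{model} is optimal apart from the value of $c$. Leng's progression has $r=1$, so it is included. Relations of higher degree are unrestricted. For example, adjoining $z_4=x+2y^3-y^4$ to \eqref{model} keeps $r=1$ and creates the cubic relation $z_0^3-2z_1^3+z_2^3=3(z_3^2-z_0^2)+3(z_4-z_0)$.

\begin{theorem}\label{four}
The conclusion of Theorem \ref{main} holds for every progression with four terms.
\end{theorem}

The only four-term progressions not of Roth type are those built from multiples of a single polynomial. For these we use the quasi-polynomial bounds in Szemer\'edi's theorem from the recent preprint \cite{OAI26}. That work is not used anywhere else in the paper.

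The starting point for Theorem \ref{main} is the following formula. For $f\colon\Z/N\Z\to\mathbb C$ and a polynomial $Q$, let $c_f(Q)=\E_zf(z)e^{-2\pi iQ(z)/N}$ if this number has modulus at least $N^{-1/8}$, and let $c_f(Q)=0$ otherwise.

\begin{theorem}\label{formula}
Let $\mathbf P$ be of Roth type. There are $t\ge1$ and $c>0$ such that, for all one-bounded $f_0,\dots,f_k$,
\[
\E_{x,y}\prod_if_i(x+P_i(y))=\sum_{(Q_0,\dots,Q_k)}\prod_ic_{f_i}(Q_i)+O(N^{-c}).
\]
The sum is over polynomials over $\Z/N\Z$ of degree at most $t$, with zero constant terms, such that $\sum_iQ_i(x+P_i(y))=0$ identically.
\end{theorem}

We do not treat all polynomial progressions. For instance, $x,x+y,x+2y,x+3y,x+y^2$ is not of Roth type. We also prove nothing about the corresponding problem in $\{1,\dots,N\}$.

\subsection{Discussion of the proof}
Consider \eqref{model}, and lift $A$ to the parabola $\{(z,z^2)\}$ in $(\Z/N\Z)^2$. Each instance of \eqref{model} gives a solution of
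\[
w_0-2w_1+w_2+2J(w_0-w_3)=0,\qquad J(a,b)=(0,a).
\]
Theorem \ref{formula} says that the number of instances is given by the part of the Fourier expansion for this equation that comes from large coefficients. We would like to apply the method of Kelley and Meka \cite{KM23,BS23} to the equation, but their sifting argument needs dense sets, and the lift of $A$ is sparse. The usual remedy is a dense model theorem. It costs an exponential and so cannot give Theorem \ref{main}.

We keep the sparse set and use only that the parabola has small Fourier coefficients. The dual functions of the equation have bounded Wiener norm, so their moments up to order $\log^cN$ are essentially the same on the parabola as on the plane. If such a moment is too large, then the dual function is large on a dense subset of the plane. We pass to a piece of this subset that admits no density increment, and put the piece in place of one of the sparse sets. After boundedly many such exchanges all the sets are dense. This is a form of the densification method of Conlon, Fox and Zhao \cite{CFZ15}, arranged so that each exchange loses only a factor $1+\eta$. It yields upper bounds for counts. We turn these into lower bounds by the positivity argument of Kelley and Meka.

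Theorem \ref{formula} is proved by Peluse's degree lowering \cite{Pel19,PP24}. As in Leng's work \cite{Len22,Len23}, we differentiate until quadratic structure remains. We replace two-step nilsequences by explicit averages attached to quasi-homomorphisms, which keeps the losses in that part of the argument polynomial.

\subsection{Organization of the paper}
Section 2 fixes notation. Section 3 proves an equidistribution result for quadratic functions, and Section 4 deduces an inverse theorem and Theorem \ref{formula}. Section 5 contains the densification argument. Theorems \ref{main} and \ref{four} are proved in Sections 6 and 7. Appendix A proves the lemmas on dense sets that we need.

\section{Notation}

We write $\F=\Z/N\Z$ and $e_N(z)=e^{2\pi iz/N}$. Constants may depend on $\mathbf P$, and $N$ is large in terms of $\mathbf P$. On an $\F$-vector space, convolutions, Fourier coefficients and $L^p$ norms are defined by averaging. The Wiener norm $\|f\|_A=\sum_\xi|\hat f(\xi)|$ is submultiplicative and dominates $\|f\|_\infty$. We write $|X|$ for the \emph{density} of a set $X$, $\#X$ for its cardinality, and $u_X=1_X/|X|$. A \emph{probability density} is a nonnegative function with mean one. We put $\Delta_hf(z)=f(z+h)\overline{f(z)}$, and $\cC$ denotes complex conjugation. \emph{Weil's bound} states that $|\E_ze_N(Q(z))|\le(\deg Q)N^{-1/2}$ when $1\le\deg Q<N$.

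We use two forms of the Cauchy--Schwarz inequality. The \emph{box inequality} states that if each $b_l$ is one-bounded and independent of $h_l$, then
\[
\Big|\E_{h_1,\dots,h_m}F(h)\prod_lb_l(h)\Big|^{2^m}\le\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^m}\cC^{|\omega|}F(h^\omega),\qquad h^\omega=(h_l^{\omega_l})_l.
\]
In particular, a set of density $\delta$ in a product of $m$ sets contains all vertices of at least a proportion $\delta^{2^m}$ of the boxes. Secondly, let $a_s,b_s$ be vectors in a real inner product space, and let $s,s'$ be independent and identically distributed. Applying Cauchy--Schwarz to $\E a_s^{\otimes p}$ and $\E b_s^{\otimes p}$ gives
\begin{equation}\label{tensor}
\big(\E\langle a_s,b_{s'}\rangle^p\big)^2\le\E\langle a_s,a_{s'}\rangle^p\cdot\E\langle b_s,b_{s'}\rangle^p.
\end{equation}

\begin{definition}[Bohr sets]
For nonempty $\Gamma\subseteq\F$ and $0<\rho\le1$, the set $B=\{z\in\F:\|\xi z/N\|_{\mathbb R/\Z}\le\rho\text{ for }\xi\in\Gamma\}$ is a Bohr set of rank $d=\#\Gamma$ and radius $\rho$. We write $B_\tau$ for the Bohr set with the same frequencies and radius $\tau\rho$. We call $B$ \emph{regular} if $\big||B_{1+\tau}|/|B|-1\big|\le100d|\tau|$ for $|\tau|\le1/(100d)$. An \emph{$M$-refinement} of $B$ is a Bohr set contained in $B$, of rank at most $d+M$ and radius at least $\rho(d+M)^{-M}$.
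\end{definition}

We have $|B|\ge\rho^d$, and $B_\tau$ is regular for some $\tau\in[1/2,1]$; see \cite[Section 4.4]{TV06}. A dilate $m\cdot B$ with $m\ne0$ is a Bohr set of the same rank and radius. An $M'$-refinement of an $M$-refinement is an $(M+M')$-refinement. The set $B^t\subseteq\F^t$ is the Cartesian power.

\begin{definition}[Spread functions]
For $\mu\colon\F^t\to[0,\infty)$, let $\operatorname{den}(\mu,B)$ be the minimum of $\|\mu*\varpi\|_\infty$ over probability densities $\varpi$ supported on $B^t$. We call $\mu$ \emph{$(\alpha,B,M)$-spread} if $\operatorname{den}(\mu,B')\le\alpha$ for every $M$-refinement $B'$ of $B$. A set is identified with its indicator function.
\end{definition}

Since $(\mu1_X)*\varpi$ is supported on $X+B^t$, every set $X$ satisfies
\begin{equation}\label{upperden}
\E\,\mu1_X\le\operatorname{den}(\mu,B)\,|X+B^t|.
\end{equation}

\section{The quadratic case}

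In Sections 3 and 4, $\mathbf P$ is of Roth type and $K\ge2$ is a parameter. The word \emph{few} means at most $K^{O(1)}$. A number is \emph{large}, and a set is \emph{dense}, if its modulus or density is at least $K^{-O(1)}$. All polynomials have degree $O(1)$. The implied constants in each conclusion depend on those in the hypotheses, and we assume $N\ge K^C$ for a sufficiently large $C$.

\subsection{Quasi-homomorphisms}
Write $\psi\sim\psi'$ if $\psi-\psi'$ takes few values. A map $\psi$ between $\F$-vector spaces is a \emph{quasi-homomorphism} if its \emph{defect} $\psi(u+v)-\psi(u)-\psi(v)$ takes few values. A map $\psi\colon\F\to\F$ is \emph{scalar} if $\psi(u)\sim\lambda u$ for some $\lambda\in\F$, which is then unique. Put $D_a\psi(u)=\psi(au)-a\psi(u)$. This is a quasi-homomorphism whenever $\psi$ is.

\begin{lemma}\label{scalar}
A quasi-homomorphism $\psi\colon\F\to\F$ is scalar in each of the following cases.
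\begin{enumerate}
\item[(i)] It agrees with a polynomial on a dense set.
\item[(ii)] The map $D_a\psi$ is scalar for a dense set of $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $\psi=q$ on a dense set $X$. For a dense set of $(u,h,h')$, the points $u,u+h,u+h',u+h+h'$ lie in $X$, and there the second difference of $q$ takes few values. By the Schwartz--Zippel lemma the second difference is a constant polynomial, so $\deg q\le1$. Thus $\psi(u)-\lambda u$ is constant on $X$ for some $\lambda$. By Ruzsa's covering lemma, few translates of $X-X$ cover $\F$. Hence $\psi(u)-\lambda u$ takes few values.

(ii) We have
\[
D_{a\pm b}\psi\sim D_a\psi\pm D_b\psi,\qquad D_{ab}\psi(u)=D_a\psi(bu)+aD_b\psi(u).
\]
Let $X$ be the given dense set. By the pigeonhole principle, for each $a\in\F$ there is $b\ne0$ with $b,ab\in X-X$. It follows that $D_a\psi(u)\sim\lambda(a)u$ for every $a$, with uniform bounds. The function $\lambda$ is additive and $\lambda(1)=0$. As $\F$ is a prime field, $\lambda=0$.

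So each $D_a\psi$ is constant on some dense set $X_a$. For $u\in X_a-X_a$ this gives $\psi(au)-a\psi(u)=a\sigma'-\sigma$, where $\sigma,\sigma'$ are values of the defect of $\psi$. By the pigeonhole principle we may fix $\sigma$, $\sigma'$ and $u\ne0$ so that this holds for a dense set of $a$. Now apply (i).
\end{proof}

\subsection{Quadratic functions}
Let $V$ be a coordinate space over $\F$ of dimension $O(1)$, and let $\psi\colon V\to V$ be a quasi-homomorphism. Consider functions of the form
\begin{equation}\label{simple}
v\mapsto e_N(\xi\cdot v)\,\E_{u\in V}\,a(u)\,b(v+u)\,e_N(\psi(u)\cdot v),\qquad|a|\le1.
\end{equation}
Let $\cQ_1(\psi)$ consist of the linear combinations of such functions with $|b|\le1$ whose coefficients have absolute sum $K^{O(1)}$. Define $\cQ(\psi)$ in the same way, but with $b\in\cQ_1(\psi)$. We call $\psi$ the \emph{slope}.

\begin{lemma}\label{closure}
These classes have the following properties.
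\begin{enumerate}
\item[(a)] If $\psi\sim\psi'$, then $\cQ(\psi)=\cQ(\psi')$.
\item[(b)] If $\Phi\in\cQ(\psi)$ and $\Phi'\in\cQ(\psi')$, then translates of $\Phi$ lie in $\cQ(\psi)$, $\overline\Phi\in\cQ(-\psi)$, and $\Phi\Phi'\in\cQ(\psi+\psi')$. If $L$ is linear and surjective, then $\Phi\circ L\in\cQ(L^T\psi L)$.
\item[(c)] If $q$ is a quadratic form, then $e_N(q)\in\cQ(-\nabla q)$.
\item[(d)] Suppose that $V=V_0\times V_1$, and that the $V_1$-component of $\psi(u_0,u_1)$ is a function $\theta(u_0)$. Then every $\Phi\in\cQ(\psi)$ has the form
\[
\Phi(v_0,v_1)=\sum_{\zeta\in V_1}c_\zeta(v_0)\,e_N\big((\zeta-\theta(v_0))\cdot v_1\big),\qquad\sum_\zeta\|c_\zeta\|_\infty\le K^{O(1)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (a)--(c) for $\cQ_1$, after which the same arguments apply to $\cQ$. For (a), split $a$ according to the value of $\psi(u)-\psi'(u)$. In (b), translates and conjugates are immediate. For products, write the second averaging variable as $u+w$, fix $w$, and use (a). For pullbacks, write the averaging variable as $Lu$. Part (c) follows from $q(v)=q(v+u)-q(u)-\nabla q(u)\cdot v$.

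For (d), first take \eqref{simple} with $|b|\le1$, and fix $v_0$ and $u_0$. As a function of $v_1$, the average over $u_1$ is a character times a convolution of one-bounded functions, so it has Wiener norm at most one. Thus every $b\in\cQ_1(\psi)$ has an expansion $b(w_0,w_1)=\sum_{\xi'}\beta(w_0,\xi')e_N(\xi'\cdot w_1)$ with $\sum_{\xi'}|\beta(w_0,\xi')|\le K^{O(1)}$.

Insert this expansion in \eqref{simple}, with $w_0=v_0+u_0$. Apart from the factor $e_N(\xi\cdot v)$, the result is
\[
\E_{w_0}\sum_{\xi'}\beta(w_0,\xi')\,a'(v_0,w_0,\xi')\,e_N\big((\xi'+\theta(w_0-v_0))\cdot v_1\big)
\]
with $|a'|\le1$. Now $\theta(w_0-v_0)=\theta(w_0)-\theta(v_0)-\sigma$, where $\sigma$ is one of few values. Grouping the terms by the value of $\xi'+\theta(w_0)-\sigma$ proves (d).
\end{proof}

\subsection{Equidistribution}
For $R\in\F[x,y]$ put
\[
\Lambda_R(f_0,\dots,f_k)=\E_{x,y}\,e_N(R(x,y))\prod_if_i(x+P_i(y)).
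\]

\begin{proposition}\label{quadratic}
If $\Phi_i\in\cQ(\psi_i)$ for each $i$ and $\Lambda_R(\Phi_0,\dots,\Phi_k)$ is large, then every $\psi_i$ is scalar.
\end{proposition}

\begin{proof}
Choose $\ell>\max_i\deg P_i$ and write $y^\ell+P_i(y)=\sum_{b=1}^\ell c_{ib}y^b$. Put $L_i(v)=\sum_bc_{ib}v_b$. Substitute $x=x_0+y^\ell$ and fix a suitable $x_0$. Then
\begin{equation}\label{curve}
\E_y\,e_N(R_1(y))\,\Psi(y,y^2,\dots,y^\ell)
\end{equation}
is large for some polynomial $R_1$, where $\Psi(v)=\prod_i\Phi_i(x_0+L_i(v))$. By Lemma \ref{closure}, $\Psi$ has a slope with components $\sum_b\psi_{ab}(v_b)$, where
\[
\psi_{ab}=\psi_{ba}=\sum_ic_{ia}c_{ib}\psi_i.
\]

It suffices to show that every $\psi_{ab}$ is scalar. Indeed, given $i$, choose disjoint sets $T,T'$ of $r$ distinguished indices, neither containing $i$. The forms $L_l$ with $l\notin T$ are linearly independent. So there is an integer vector $v$ with $L_i(v)\ne0$ and $L_l(v)=0$ for $l\notin T\cup\{i\}$. Choose $v'$ similarly for $T'$. Then $\sum_{a,b}v_av'_b\psi_{ab}=L_i(v)L_i(v')\psi_i$.

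We argue by downward induction on $W=a+b\ge2$. Suppose that $\psi_{ab}$ is scalar whenever $a+b>W$. Multiplying $\Psi$ by a quadratic phase and changing $R_1$, we may assume that these $\psi_{ab}$ vanish. We also set $\psi_{ab}=0$ if $a$ or $b$ exceeds $\ell$.

\emph{Step 1: differencing.} Let $s=W-1$. By Cauchy--Schwarz, the average of the $s$-fold derivative $\Delta_{h_1}\cdots\Delta_{h_s}$ of the summand in \eqref{curve} is large. Let $V'$ have one coordinate $v_{\mathfrak m}$ for each monomial $\mathfrak m$ in $y,h_1,\dots,h_s$ of degree between $1$ and $\ell$, and let $[\mathfrak m]$ be the corresponding multinomial coefficient. For $\omega\in\{0,1\}^s$, the vector $((y+\omega\cdot h)^b)_b$ is the image of the vector of these monomials under a surjective linear map $L_\omega\colon V'\to\F^\ell$.

By Lemma \ref{closure}, the function $\prod_\omega\cC^{s-|\omega|}\Psi\circ L_\omega$ has a slope whose $\mathfrak m$-component is
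\[
\sum_{\mathfrak m':\ h_1\cdots h_s\mid\mathfrak m\mathfrak m'}[\mathfrak m][\mathfrak m']\,\psi_{\deg\mathfrak m,\deg\mathfrak m'}(v_{\mathfrak m'}).
\]
All other $\mathfrak m'$ cancel in the alternating sum over $\omega$. Suppose that $y\mid\mathfrak m$. A nonzero term has $\deg(\mathfrak m\mathfrak m')\le s+1$. Hence $\mathfrak m'=h_S:=\prod_{l\in S}h_l$ and $\mathfrak m=yh_{[s]\setminus S}$ for some nonempty $S\subseteq[s]$.

So Lemma \ref{closure}(d) applies, with $V_1$ given by the monomials divisible by $y$. At the vector of monomials we have $\theta(v_0)\cdot v_1=y\Theta(h)$, where
\[
\Theta(h)=\sum_{\emptyset\ne S\subseteq[s]}h_{[s]\setminus S}\,\chi_{\#S}(h_S),\qquad\chi_j=j!\,(W-j)!\,\psi_{W-j,j}.
\]
After fixing $\zeta$ by the pigeonhole principle, we obtain a single polynomial $R_2$ for which
\[
\E_h\big|\E_y\,e_N(R_2(y,h)-y\Theta(h))\big|
\]
is large. By Weil's bound, the phase is constant in $y$ for a dense set of $h$. Therefore $\Theta$ agrees with a polynomial on a dense set.

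\emph{Step 2: each $\chi_j$ is scalar.} Suppose that this is known for all indices larger than $j$. After passing to a dense subset, the terms of $\Theta$ with $\#S>j$ are polynomials. Fix suitable nonzero $h_{j+1},\dots,h_s$. Every remaining $S$ other than $[j]$ omits some $l\le j$. So, on a dense subset of $(\F^\times)^j$,
\[
\frac{\chi_j(h_1\cdots h_j)}{h_1\cdots h_j}=\frac{q(h)}{h_1\cdots h_j}+\sum_{l=1}^jg_l(h),
\]
where $q$ is a polynomial and $g_l$ does not depend on $h_l$.

Apply the box inequality in $h_2,\dots,h_j$, take the alternating sum over a box, and multiply by $h_1$. This removes $g_2,\dots,g_j$. With $a_l=h_l^1/h_l^0$, it shows that for a dense set of $(a_2,\dots,a_j)$, the map $D_{a_2}\cdots D_{a_j}\chi_j$ agrees with a polynomial on a dense set. By Lemma \ref{scalar}(i) this map is scalar. Applying Lemma \ref{scalar}(ii) $j-1$ times shows that $\chi_j$ is scalar. This completes both inductions.
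\end{proof}

\section{The inverse theorem and the asymptotic formula}

\subsection{Degree lowering}
We use the following consequence of PET induction \cite[Proposition 2.2]{Pel19}. For every progression there are $s$ and $c>0$ such that $|\Lambda_0(f)|\le\min_i\|f_i\|_{U^s}^c+O(N^{-c})$ for one-bounded $f_i$. The same holds for $\Lambda_R$, with $s$ and $c$ depending also on $\deg R$. To see this, write $R$ as a sum of polynomials in $x+ay$ for $\deg R+1$ suitable integers $a$, and adjoin these terms to the progression.

\begin{proposition}\label{lowering}
Let $J\subseteq\{0,\dots,k\}$. Suppose that $f_i$ is one-bounded for $i\in J$, that $f_i\in\cQ(\psi_i)$ for $i\notin J$, and that $\Lambda_R(f)$ is large. Then:
\begin{enumerate}
\item[(i)] $\psi_i$ is scalar for every $i\notin J$;
\item[(ii)] for each $j\in J$ there is a polynomial $Q$, of degree bounded in terms of $\mathbf P$ and $\deg R$, such that $\Lambda_R$ stays large when $f_j$ is replaced by $e_N(Q)$.
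\end{enumerate}
\end{proposition}

\begin{proof}
We induct on $\#J$. The case $J=\emptyset$ is Proposition \ref{quadratic}. Part (i) follows from (ii) and the inductive hypothesis, since $Q$ can be absorbed into $R$ and $1\in\cQ(0)$.

To prove (ii), rescale so that every $f_i$ is one-bounded, and define
\[
\cD(z)=\E_yG(z,y),\qquad G(z,y)=e_N\big(R(z-P_j(y),y)\big)\prod_{i\ne j}f_i\big(z-P_j(y)+P_i(y)\big).
\]
Then $\|\cD\|_2$ is large, so $\Lambda_R$ is large when $f_j=\overline\cD$. Hence $\|\cD\|_{U^s}$ is large.

We claim that if $m\ge1$ and $\|\cD\|_{U^{m+2}}$ is large, then $\|\cD(z)e_N(\lambda z^{m+1})\|_{U^{m+1}}$ is large for some $\lambda$. The new function has the same form as $\cD$, with a different $R$. So we may iterate the claim down to $U^2$, and (ii) follows.

To prove the claim, choose a dense set $\mathcal H\subseteq\F^m$ and a function $\phi$ such that $\E_z\Delta_h\cD(z)e_N(\phi(h)z)$ is large for all $h\in\mathcal H$. Say that a function of $h$ has \emph{low rank} if it is a sum of functions, each independent of one coordinate.

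\emph{Step 1: quadratic structure.} Write $h=(g,u)$ with $u\in\F$. For a dense set $\mathcal G$ of $g$, the fibre of $\mathcal H$ over $g$ is dense. By \cite[Proposition 6.1]{Gow01}, the graph of $\phi(g,\cdot)$ over this fibre contains $K^{-O(1)}N^3$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem, the fibre has a dense subset $\mathcal H_g$ over which the graph $\Gamma$ has doubling $K^{O(1)}$.

Few translates of $\mathcal H_g-\mathcal H_g$ cover $\F$. So $\phi(g,\cdot)$ extends from $\mathcal H_g$ to a map $\psi_g\colon\F\to\F$ whose graph lies in few translates of $\Gamma-\Gamma$. A vertical line meets $3\Gamma-3\Gamma$ in at most $\#(4\Gamma-3\Gamma)/\#\Gamma$ points. By the Pl\"unnecke--Ruzsa inequality, $\psi_g$ is therefore a quasi-homomorphism.

Let $F_g=\Delta_g\cD$ and $\mathcal TF(z)=\E_ua(u)F(z+u)e_N(\psi_g(u)z)$. For a suitable one-bounded $a$, the inner product $\langle\mathcal TF_g,F_g\rangle$ is large. Put $\Phi_g=\mathcal T^*\mathcal TF_g$. Then $\langle F_g,\Phi_g\rangle=\|\mathcal TF_g\|_2^2$ is large and positive. The operator $\mathcal T^*$ has the same form as $\mathcal T$, with $-\psi_g(-u)\sim\psi_g(u)$ in place of $\psi_g(u)$. Hence $\Phi_g\in\cQ(\psi_g)$.

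\emph{Step 2: linearity in one coordinate.} The average $\E_g1_{\mathcal G}(g)\langle F_g,\Phi_g\rangle$ is large. Expand the factor $\cD(z+\sum_lg_l)$ of $F_g(z)$ as an average over $y$. Every other factor of $F_g(z)$ is independent of some $g_l$. By the box inequality, for a dense set of $(g^0,g^1)$ all the $g^\omega$ lie in $\mathcal G$ and
\[
\E_{z,y}\prod_{\omega\in\{0,1\}^{m-1}}\cC^{|\omega|}\Big(G\big(z+\textstyle\sum_lg_l^\omega,\,y\big)\,\overline{\Phi_{g^\omega}(z)}\Big)
\]
is large. This is an average $\Lambda_{R'}(f')$ to which the inductive hypothesis applies, with $J\setminus\{j\}$ in place of $J$. Thus $\sum_\omega(-1)^{|\omega|}\psi_{g^\omega}$ is scalar.

Fix $g^1$. For each remaining $g=g^0$, pass to a dense subset of $\mathcal H_g$ on which this sum differs from its linear part by a constant. On a dense subset of $\mathcal H$ we then have
\[
\phi(h)=h_m\lambda_m(h)+(\text{low rank}),
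\]
with $\lambda_m$ independent of $h_m$. Repeating Steps 1 and 2 for each coordinate in turn, we may assume that on $\mathcal H$ there is such a representation for every coordinate.

\emph{Step 3: conclusion.} The boxes $(h^0,h^1)$ with all vertices in $\mathcal H$ and with $h_l^0\ne h_l^1$ for all $l$ form a dense set $\mathcal X\subseteq(\F^2)^m$. On $\mathcal X$ consider the ratio
\[
\sum_\omega(-1)^{|\omega|}\phi(h^\omega)\Big/\prod_l(h_l^0-h_l^1).
\]
By Step 2, it takes the same value at two points of $\mathcal X$ that differ in only one of the $m$ factors. By the box inequality in $(\F^2)^m$, it is constant on a dense subset of $\mathcal X$. Fixing $h^1$, we find that $\phi(h)=\lambda'h_1\cdots h_m+\phi'(h)$ on a dense subset of $\mathcal H$, with $\phi'$ of low rank.

Let $\cD'(z)=\cD(z)e_N(\lambda'z^{m+1}/(m+1)!)$. Then $\E_h|\E_z\Delta_h\cD'(z)e_N(\phi'(h)z)|$ is large. This is an average of $\cD'(z+\sum_lh_l)$ against one-bounded functions, each independent of one of $z,h_1,\dots,h_m$. By the box inequality, $\|\cD'\|_{U^{m+1}}$ is large.
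\end{proof}

\begin{corollary}\label{inverse}
There is $t=t(\mathbf P)\ge1$ such that, if the $f_i$ are one-bounded and $\Lambda_0(f)$ is large, then each $f_j$ has large correlation with $e_N(Q)$ for some $Q$ of degree at most $t$.
\end{corollary}

\begin{proof}
Use Proposition \ref{lowering}(ii) to replace the other functions by polynomial phases. Then $\E_zf_j(z)\E_ye_N(R(z,y))$ is large for some $R$ whose degree is bounded in terms of $\mathbf P$. If $R$ depended on $y$, the inner average would be $O(N^{-1/2})$ for all but $O(1)$ values of $z$.
\end{proof}

\subsection{The linear system on the moment curve}
From now on, $t$ is as in Corollary \ref{inverse}, $G=\F^t$, and $\gamma(z)=(z,z^2,\dots,z^t)$. For $f\colon\F\to\mathbb C$, let $\tilde f$ be the function on $G$ that equals $N^{t-1}f(z)$ at $\gamma(z)$ and vanishes off the curve. Let $\nu=\tilde1$. By Weil's bound, $|\hat\nu(\xi)|\le tN^{-1/2}$ for $\xi\ne0$.

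For $|\mu|\le\nu$, let $\mu^\flat$ be the sum of those terms in the Fourier series of $\mu$ with $|\hat\mu(\xi)|\ge N^{-1/8}$. If $g$ has at most $N^{1/3}$ nonzero Fourier coefficients, then $|\langle\mu,g\rangle|^2\le\E\,\nu|g|^2\le2\|g\|_2^2$. So the sum of any $N^{1/3}$ or fewer of the numbers $|\hat\mu(\xi)|^2$ is at most $2$, and $\mu^\flat$ has at most $2N^{1/4}$ terms. We obtain, for every $g$,
\begin{equation}\label{head}
\|\mu^\flat\|_2\le2,\qquad|\E(\mu-\mu^\flat)g|\le N^{-1/8}\|g\|_A,\qquad|\E(\nu-1)g|\le N^{-1/8}\|g\|_A.
\end{equation}

The tuples $(\xi_i)\in(\mathbb Q^t)^{k+1}$ with $\sum_i\xi_i\cdot\gamma(z_i)=0$ identically form a space of some dimension $n$. Choose integer $n\times t$ matrices $\pi_i$ so that this space is $\{(\pi_i^T\xi)_i:\xi\in\mathbb Q^n\}$. For large $N$ the same description is valid over $\F$. Setting $y=0$ shows that $\sum_i\pi_i=0$. Write $\pi_Tw=\sum_{l\in T}\pi_lw_l$ for $w\in G^T$.

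If $T$ is a set of $r$ distinguished indices, then $\pi_T$ is surjective, both over $\mathbb Q$ and over $\F$. Otherwise there is a nonzero relation $\sum_iQ_i(z_i)=0$ with $Q_l=0$ for $l\in T$. Differentiating it $\max_i\deg Q_i-1$ times in $x$ gives a nonzero linear relation that vanishes on $T$, which is impossible.

\begin{definition}
Given fixed integer $n\times t$ matrices $(\pi_i)_{i\in I}$, the space $H=\{w\in G^I:\sum_i\pi_iw_i=0\}$ is a \emph{Roth system} if for each $j\in I$ there are disjoint $T,T'\subseteq I\setminus\{j\}$ such that $\pi_T$ and $\pi_{T'}$ are surjective over $\mathbb Q$.
\end{definition}

The matrices above define a Roth system, which we call $H_{\mathbf P}$.

\begin{lemma}\label{wiener}
Let $H$ be a Roth system, let $\omega\colon H\to\mathbb C$, and suppose that $\|F_i\|_2\le2$ for $i\ne j$. Then the \emph{dual function}
\[
\cD(u)=\E_{w\in H:\,w_j=u}\ \omega(w)\prod_{i\ne j}F_i(w_i)
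\]
satisfies $\|\cD\|_A\ll\|\omega\|_A$.
\end{lemma}

\begin{proof}
A character of $H$ is a product of characters of the coordinates, so we may assume that $\omega=1$. Then $\cD(u)=\sum_\xi e_N(-\pi_j^T\xi\cdot u)\prod_{i\ne j}\hat F_i(\pi_i^T\xi)$. The map $\xi\mapsto(\pi_l^T\xi)_{l\in T}$ is injective, and likewise for $T'$. Apply Cauchy--Schwarz and Parseval's identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
The main term in the theorem is $\E_{w\in H_{\mathbf P}}\prod_i\tilde f_i^{\,\flat}(w_i)$. Let $\mathcal E(f)$ be $\Lambda_0(f)$ minus this main term. Suppose that $|\mathcal E(f)|\ge1/K$, where $K=N^c$ and $c$ is sufficiently small.

Fix $j$. By Lemma \ref{wiener} and \eqref{head}, the main term is $\E_zf_j(z)\cD(\gamma(z))+O(N^{-1/8})$, where $\|\cD\|_A\ll1$ and $\cD$ does not depend on $f_j$. Hence $\mathcal E(f)=\E f_j\Psi+O(N^{-1/8})$ for a function $\Psi=O(1)$ that does not depend on $f_j$. It follows that $\|\Psi\|_2$ is large. So, when $f_j$ is replaced by $\overline\Psi$, either $\Lambda_0$ or $\E_z\overline{\Psi(z)}\cD(\gamma(z))$ is large. In both cases $\Psi$ has large correlation with a polynomial phase of degree at most $t$, by Corollary \ref{inverse} or by the bound on $\|\cD\|_A$. Therefore $\mathcal E$ stays large when $f_j$ is replaced by some $e_N(\xi_j\cdot\gamma)$.

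Do this for each $j$ in turn. Then $\tilde f_i^{\,\flat}(w)=e_N(\xi_i\cdot w)$ for all $i$. If $\sum_i\xi_i\cdot\gamma(z_i)$ vanishes identically, both terms of $\mathcal E$ equal one. Otherwise the main term is zero and $\Lambda_0=O(N^{-1/2})$. This is a contradiction.
\end{proof}

\section{Densification}

In this section $\eta\in(0,1/10)$ is fixed, and constants may depend on it. We need two lemmas on dense sets, which are proved in Appendix A. In both, $L\ge2$ and $B$ is a Bohr set.

\begin{lemma}[Spread pieces]\label{piece}
Let $U\subseteq G$ be nonempty with $|U|\ge e^{-L}|U+B^t|$, and let $M\ge1$. There are a nonempty set $U'\subseteq U$, a number $\beta\in[e^{-L},2]$ and an $O(LM)$-refinement $B'$ of $B$ such that $U'$ is $(\beta,B',M)$-spread and
\[
\beta\,|U'+B'^t|\le(1+\eta)|U'|.
\]
\end{lemma}

\begin{lemma}[Rectangles]\label{rectangle}
There is $C=C(\eta)$ with the following property. Let $A\subseteq G$ be $(\alpha,B,L^C)$-spread, with $\alpha\ge e^{-L}$. If $U,V$ are nonempty, $|U|\ge e^{-L}|U+B^t|$ and $|V|\ge e^{-L}|V+B^t|$, then
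\[
\E_{u\in U,\,v\in V}1_A(u+v)\le(1+\eta)\alpha.
\]
\end{lemma}

Let $H\subseteq G^I$ be a Roth system, and put $B_H=H\cap(B^t)^I$. For each $j$, with $T,T'$ as in the definition, fix rational linear maps $\sigma_j,\sigma_j'\colon G\to H$ such that the $j$-th coordinates of $\sigma_j(u)$ and $\sigma'_j(u)$ equal $u$, the vector $\sigma_j(u)$ is supported on $T\cup\{j\}$, and $\sigma_j'(u)$ is supported on $T'\cup\{j\}$. Let $m_0$ be a fixed positive integer that clears their denominators. Let $c_0>0$ be sufficiently small in terms of $m_0$ and these maps.

Given $B$ of rank $d$, choose $\tau\in[c_0/2,c_0]$ so that $S=m_0\cdot B_\tau$ is regular, and put
\[
S'=S_{c_0\eta/d},\qquad\kappa=u_{S^t}*u_{S'^t},\qquad Y=S^t+S'^t,\qquad Y^+=Y+S'^t.
\]
We call $\kappa$ the \emph{kernel of $B$}. It is an even probability density supported on $Y$. The set $S'$ is an $O(1)$-refinement of $B$, and
\begin{equation}\label{kernel}
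\|\kappa\|_\infty|Y^+|\le1+\eta,\qquad\sigma_j(Y^+)\cup\sigma'_j(Y^+)\subseteq(B_{1/(4\#I)})_H.
\end{equation}
By \eqref{upperden}, if $\operatorname{den}(\mu,S')\le\alpha$ then
\begin{equation}\label{kernelbound}
\|\mu*\kappa\|_\infty\le(1+\eta)\alpha.
\end{equation}

Call $\mu$ \emph{sparse} if $0\le\mu\le\nu$. We also allow indicator functions of subsets of $G$, and for these we define $\mu^\flat=\mu$. If $B'$ has rank and $\log(1/\text{radius})$ at most $(\log N)^{1/3}$, then functions of both kinds satisfy
\begin{equation}\label{trivial}
\operatorname{den}(\mu,B')\le3/2.
\end{equation}
To see this, take $\varpi$ to be the convolution square of $u_{(B'_{1/2})^t}$ and use \eqref{head}.

\begin{proposition}[Upper counting lemma]\label{upper}
There is $C=C(H,\eta)$, independent of $N$, with the following property. Let $2\le L\le Z$ and $N\ge\exp(Z^C)$. Let $B$ have rank at most $Z$ and radius at least $e^{-Z}$. For each $i\in I$, let $\mu_i$ be a sparse function or an indicator function that is $(\alpha_i,B,L^C)$-spread, where $e^{-L}\le\alpha_i\le2$. Let $\omega\colon H\to[-1,1]$ be supported on $X\subseteq H$, with $\|\omega\|_A\le e^Z$.
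\begin{enumerate}
\item[(a)] With densities taken in $H$,
\[
\Big|\E_{w\in H}\,\omega(w)\prod_i\mu_i^\flat(w_i)\Big|\le(1+\eta)\,|X+B_H|\prod_i\alpha_i.
\]
\item[(b)] Let $\cD$ be the dual function of $\omega$ and $(\mu_i^\flat)_{i\ne j}$. Let $v(x)$ be the density of $X+B_H$ in the fibre $\{w\in H:w_j=x\}$. For all $x\in G$ and $1\le p\le L^2$,
\[
\big(\E_u\,\kappa(u-x)|\cD(u)|^p\big)^{1/p}\le(1+\eta)\,v(x)\prod_{i\ne j}\alpha_i+e^{-Z^4}.
\]
\end{enumerate}
\end{proposition}

It is essential that the depth $L^C$ of spreadness does not depend on $Z$.

\begin{proof}
Let $(\mathrm a)_m$ be statement (a) when at most $m$ of the functions are sparse. Let $(\mathrm b)_m$ be statement (b) when at most $m$ of the $\mu_i$ with $i\ne j$ are sparse. Each is understood to hold for every $\eta$. We prove $(\mathrm a)_0$, and then $(\mathrm a)_m\Rightarrow(\mathrm b)_m\Rightarrow(\mathrm a)_{m+1}$. Throughout, $\eta'$ is a small constant multiple of $\eta$. We may assume that $L$ and $Z$ exceed a large constant and that $X\ne\emptyset$.

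\emph{Proof of $(\mathrm a)_0$.} Let $j\in J\subseteq I$ and $X_0\subseteq H$. Put $E=\sigma_j(S^t)+\sigma'_j(S^t)$, which is symmetric, and let $X_1=X_0+E$ and $X_2=X_1+E$. Then
\[
\E_w1_{X_0}(w)\prod_{i\in J}\mu_i(w_i)\le\E_w1_{X_1}(w)\,\E_{u,u'\in S^t}\prod_{i\in J}\mu_i\big((w+\sigma_ju+\sigma_j'u')_i\big).
\]
For fixed $w$, the factor with $i=j$ is $\mu_j(w_j+u+u')$. Every other factor depends on at most one of $u,u'$, so together they form the indicator function of a rectangle in $S^t\times S^t$.

Let $L'$ be a large constant multiple of $L$. If the rectangle has relative density at least $e^{-L'}$, apply Lemma \ref{rectangle} with the Bohr set $S'$. Otherwise use the trivial bound. This gives
\[
\E_w1_{X_0}\prod_{i\in J}\mu_i\le(1+\eta')\,\alpha_j\,\E_w1_{X_2}\prod_{i\in J\setminus\{j\}}\mu_i+e^{-L'}|X_2|.
\]
Start from $X_0=X$ and $J=I$, and remove the indices one at a time. By \eqref{kernel}, all the sets that arise lie in $X+B_H$. This proves $(\mathrm a)_0$.

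\emph{Proof that $(\mathrm a)_m$ implies $(\mathrm b)_m$.} Put $\alpha'=\prod_{i\ne j}\alpha_i$. We first prove the following for a suitable constant $C'$.

\smallskip
\noindent\emph{Claim. Let $L'\ge L$. Suppose that each $\mu_i$ with $i\ne j$ is $(\alpha_i,B,L'^{C'})$-spread and that $N\ge\exp((Z+L')^{C'})$. Then the set of $u\in x+Y$ with $|\cD(u)|>(1+\eta/2)\alpha'v(x)$ has density at most $2e^{-L'}|Y^+|$.}
\smallskip

Suppose not. The function $\cD$ is real, so it has constant sign on a part $U$ of this set with $|U|\ge e^{-L'}|U+S'^t|$. Let $C_m$ be the exponent in $(\mathrm a)_m$ for $\eta'$. Apply Lemma \ref{piece} to $U$ and $S'$, with $\eta'$ and $M=L'^{C_m}+2$, to obtain $U'$, $\beta$ and $B'$. Put $B''=B'_{1/4}$ and
\[
\chi=1_{U'+B''^t}*u_{B''^t}.
\]
Then $0\le\chi\le1$, $\chi=1$ on $U'$, and $\|\chi\|_A\le\exp((Z+L')^{O(1)})$.

We apply $(\mathrm a)_m$ with the Bohr set $B''$, with $1_{U'}$ in position $j$, and with the weight $\omega(w)\chi(w_j)$. This is allowed for large $C'$, since $B''$ is an $O(L'M)$-refinement of $B$. Let $X'$ be the support of the new weight. If $w\in X'+B''_H$, then $w_j\in U'+B'^t\subseteq x+Y^+$. By \eqref{kernel}, the point $w-\sigma_j(w_j-x)$ then lies in $X+B_H$, and its $j$-th coordinate is $x$. Hence $|X'+B_H''|\le v(x)|U'+B'^t|$. We conclude that
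\[
|\E\,1_{U'}\cD|\le(1+\eta')\,\alpha'\beta\,v(x)\,|U'+B'^t|\le(1+\eta')^2\alpha'v(x)|U'|.
\]
This contradicts the definition of $U$ and proves the claim.

We use the claim twice. Give $u$ the distribution $\kappa(u-x)$. By \eqref{kernel}, the exceptional set in the claim has probability at most $4e^{-L'}$.
\begin{itemize}
\item Taking $L'=L^4$, we get $|\cD(u)|\le(1+\eta/2)\alpha'v(x)$ outside an event of probability $4e^{-L^4}$.
\item Take $L'=Z^{10}$ and replace every $\alpha_i$ by $2$, which \eqref{trivial} permits. We get $|\cD(u)|\ll v(x)$ outside an event of probability $4e^{-Z^{10}}$.
\end{itemize}
Finally, $\|\cD\|_\infty\ll e^Z$ by Lemma \ref{wiener}. Since $p\le L^2$ and $\alpha'\ge e^{-O(L)}$, these three bounds and Minkowski's inequality give $(\mathrm b)_m$.

\emph{Proof that $(\mathrm b)_m$ implies $(\mathrm a)_{m+1}$.} Choose $j$ with $\mu_j$ sparse. By \eqref{head} and Lemma \ref{wiener}, the left side of (a) is at most $\E\mu_j|\cD|+e^{-Z^4}$. Let $p\le L^2$ be an even integer so large that $\alpha_j^{-1/p}\le1+\eta'$. By H\"older's inequality, \eqref{kernelbound} and $\mu_j\le\nu$,
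\[
\E_u\,\kappa(u-x)\mu_j(u)|\cD(u)|\le\big((1+\eta')\alpha_j\big)^{1-1/p}\big(\E_u\,\nu(u)\kappa(u-x)\cD(u)^p\big)^{1/p},
\]
where $\kappa$ is now the kernel for $\eta'$. The function $\kappa(\cdot-x)\cD^p$ has Wiener norm at most $\exp(Z^{O(1)})$. So by \eqref{head} we may delete $\nu$, at a cost of $e^{-Z^4}$ after taking the $p$-th root.

Now apply $(\mathrm b)_m$ and average over $x$, using $\E_xv(x)=|X+B_H|$. The additive errors are absorbed, because $|X+B_H|\prod_i\alpha_i\ge e^{-O(Z^2)}$.
\end{proof}

\section{Progressions of Roth type}

We now prove Theorem \ref{main}. If $r=0$ then $n=0$, and the result follows from Theorem \ref{formula}. So assume that $r\ge1$.

Let $\eta$ be a small constant. In this section, constants in $O(\eta)$ and $\ll$ do not depend on $\eta$, while exponents in $L^{O(1)}$ may. Let $L=C_\eta\log(2/\delta)$ with $C_\eta$ large, and assume that $\log N$ exceeds a large power of $L$. Every main term below is at least $\exp(-L^{O(1)})$. The errors from \eqref{head} are $N^{-1/8}\exp(L^{O(1)})$. They and their $p$-th roots, for $p\le L^2$, are therefore absorbed without further comment.

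\subsection{Localization}
Let $\mu=\widetilde{1_A}$. For the trivial Bohr set $\F$ we have $\operatorname{den}(\mu,\F)=\delta$. Let $C_1$ be a large constant. As long as some $L^{C_1}$-refinement increases $\operatorname{den}(\mu,\cdot)$ by a factor greater than $1+\eta$, pass to it. By \eqref{trivial} this stops after $O(L/\eta)$ steps. We obtain a Bohr set $B$, of rank $d\le L^{O(1)}$ and radius at least $\exp(-L^{O(1)})$, such that
\[
\mu\text{ is }(\alpha,B,L^{C_1})\text{-spread},\qquad\alpha=(1+\eta)\operatorname{den}(\mu,B)\in[\delta,2].
\]

Partition the distinguished indices as $T_1\cup T_2\cup\{j\}$ with $\#T_1=\#T_2=r$. Below, $T$ denotes either $T_1$ or $T_2$. Put $n'=rt-n$. Complete $\pi_T$ to an integer matrix
\[
\iota_T=(\pi_T,\pi_T')\colon G^T\to\F^n\times\F^{n'}
\]
that is invertible over $\mathbb Q$. Define the \emph{doubled system}
\[
H_T=\{(w,w',u)\in G^T\times G^T\times G:\ \pi_Tw-\pi_Tw'=\pi_ju\}.
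\]
This is a Roth system. For the coordinate $u$ we use the two copies of $T$. For a coordinate $l$ in one copy of $T$, we use the other copy, and the same copy with $l$ replaced by $j$.

Choose $m_0$ and $c_0$ to be suitable for both doubled systems and also for the maps $\iota_T^{\pm1}$ and $\pi_i$. Take a regular Bohr set $E=m_0\cdot B_\tau$ with $\tau\in[c_0/2,c_0]$, so that $\iota_T^{-1}(E^{rt})\subseteq B_{1/2}^{rt}$. Put
\[
b=|E|,\qquad\varepsilon=c_0\eta/d,\qquad E'=E_\varepsilon,\qquad E''=E_{c_0\varepsilon}.
\]
The maps $\iota_T$, and the maps $w\mapsto\sum_{i\in J}\pi_iw_i$ for all sets of indices $J$, send vectors with entries in $E''$ to vectors with entries in $E'$.

Let $\kappa$ be the kernel of $E''$, and let $\lambda=\kappa*\kappa$. This is a probability density on $E''^t$ with nonnegative Fourier coefficients. Let $\chi=1_{E_{1-\varepsilon}}*u_{E'}$. It is even, takes values in $[0,1]$, is supported on $E$, and equals one on $E_{1-2\varepsilon}$. For a vector $e$, write $\chi(e)$ for the product of the values of $\chi$ at its entries. The functions $\lambda$ and $\chi$ have Wiener norm $\exp(L^{O(1)})$.

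We next choose a base point. Take a probability density $\varpi$ on $E''^t$ with $g:=\alpha^{-1}\mu*\varpi\le1$. For $l\in T$, let $\varrho_l$ be the distribution of $w_l$ when $w$ is uniform on the symmetric set
\[
W_T=\iota_T^{-1}(E_{1-4\varepsilon}^{rt}).
\]
The $2r+1$ probability densities $\lambda$ and $\varrho_l*\varpi$, for $l\in T_1\cup T_2$, are supported on $B^t$. The convolution of each with $\mu$ is everywhere at most $(1+\eta)\alpha$. By the definition of $\operatorname{den}(\mu,B)$, the convolution of their average with $\mu$ is at least $\alpha/(1+\eta)$ at some point.

We translate $\mu$, $\nu$ and $\gamma$ so that this point becomes $0$. Translation does not affect \eqref{head}, and it preserves $H_{\mathbf P}$ because $\sum_i\pi_i=0$. We then have
\begin{equation}\label{means}
\E\,\mu\lambda\ge(1-O(\eta))\alpha,\qquad\E\,g\varrho_l\ge1-O(\eta)\quad(l\in T_1\cup T_2).
\end{equation}

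\subsection{Two estimates}
For $e\in\F^n$ define
\[
M_T(e)=\alpha^{-r}b^{-n'}\chi(e)\,\E_{e'\in\F^{n'}}\,\chi(e')\prod_{l\in T}\mu^\flat\big(\iota_T^{-1}(e,e')_l\big).
\]
By \eqref{head}, $\|M_T\|_2\le\exp(L^{O(1)})$. For a real function $F$ on $\F^n$, write $F\circ F(e)=\E_{e_1}F(e_1)F(e_1-e)$.

\begin{lemma}\label{two}
The following estimates hold.
\begin{enumerate}
\item[(i)] $M_T*\chi(e)\ge(1-O(\eta))b^n$ for all $e\in E'^n$.
\item[(ii)] $\big(\E_u\lambda(u)|M_T\circ M_T(\pi_ju)|^p\big)^{1/p}\le(1+O(\eta))b^n$ for $1\le p\le L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have
\[
\alpha^rb^{n'}\,M_T*\chi(e)=\E_{w\in G^T}\,\chi(\iota_Tw)\,\chi(e-\pi_Tw)\prod_{l\in T}\mu^\flat(w_l).
\]
Expanding the weight in characters and using \eqref{head}, we may replace $\mu^\flat$ by $\mu$. The weight is nonnegative and equals one on $W_T+E''^{rt}$. Smoothing each coordinate by $\varpi$, we see that the average is at least
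\[
\alpha^r|W_T|\,\E_{w\in W_T}\prod_lg(w_l).
\]
Now use $|W_T|\ge(1-O(\eta))b^{rt}$, the inequality $\prod_lg(w_l)\ge1-\sum_l(1-g(w_l))$, and \eqref{means}.

(ii) Apply Proposition \ref{upper}(b) to $H_T$ and the Bohr set $E''$, with the weight $\chi(\iota_Tw)\chi(\iota_Tw')$ and with $Z=L^{O(1)}$ sufficiently large. The spreadness hypothesis holds if $C_1$ is large enough. The dual function is $\alpha^{2r}b^{2n'}M_T\circ M_T(\pi_ju)$. On the enlarged support, $\iota_Tw$ and $\iota_Tw'$ have entries in $E_{1+\varepsilon}$. So every fibre has density at most $(1+O(\eta))b^{n+2n'}$. This proves the bound for each translate of $\kappa$, and $\lambda$ is an average of such translates.
\end{proof}

\subsection{From upper bounds to a lower bound}
Put $F_T=M_T-\chi$, and define
\[
\Upsilon(u)=b^{-n}F_T\circ F_T(\pi_ju),\qquad\Xi(u)=b^{-n}|M_T\circ M_T(\pi_ju)|.
\]
In the next two paragraphs, expectations and norms are taken with respect to $\lambda$. Since $\chi*\chi\le b^n$, Lemma \ref{two}(i) gives $\Upsilon\le\Xi-1+O(\eta)$ on the support of $\lambda$. By Lemma \ref{two}(ii), $\|\Xi\|_{L^2\text{-th moment}}:=(\E\,\Xi^{L^2})^{1/L^2}\le1+C_2\eta$ for a constant $C_2$.

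Choose an even integer $p\in[L,2L]$. Splitting according to whether $\Xi\le1+3C_2\eta$, we find
\[
\E(\Xi-1)_+^{p+1}\le(3C_2\eta)^{p+1}+(1+3C_2\eta)^{p+1}\Big(\frac{1+C_2\eta}{1+3C_2\eta}\Big)^{L^2}\le O(\eta)^{p+1},
\]
because $L$ is large in terms of $\eta$. Both $\Upsilon$ and $\lambda$ have nonnegative Fourier coefficients, so $\E\Upsilon^{p+1}\ge0$. As $p+1$ is odd, it follows that $\E|\Upsilon|^{p+1}\le2\E\Upsilon_+^{p+1}$. Therefore $\|\Upsilon\|_p\le\|\Upsilon\|_{p+1}\ll\eta$.

Fix $e\in\F^n$. Apply \eqref{tensor} to the functions $F_{T_1}(\cdot-\pi_js)$ and $F_{T_2}(e-\cdot-\pi_js)$, with $s$ distributed according to $\kappa$. This gives
\[
\big(\E_u\lambda(u)\,|F_{T_1}*F_{T_2}(e-\pi_ju)|^p\big)^{1/p}\ll\eta b^n.
\]
We have $\|F_{T_1}*F_{T_2}\|_A\le\exp(L^{O(1)})$. So by \eqref{head} the same bound holds with $\nu\lambda$ in place of $\lambda$, and hence with $\mu\lambda$. Since $\E\mu\lambda\ge e^{-p}$, H\"older's inequality gives
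\begin{equation}\label{flat}
\E_u\,\mu(u)\lambda(u)\,|F_{T_1}*F_{T_2}(e-\pi_ju)|\ll\eta b^n\,\E\mu\lambda.
\end{equation}
Also, by Lemma \ref{two}(i), on $E'^n$ we have
\begin{equation}\label{mainterm}
\begin{aligned}
M_{T_1}*M_{T_2}&=F_{T_1}*F_{T_2}+M_{T_1}*\chi+M_{T_2}*\chi-\chi*\chi\\
&\ge F_{T_1}*F_{T_2}+(1-O(\eta))b^n.
\end{aligned}
\end{equation}

\subsection{Completing the proof}
Let $J=\{0,\dots,k\}\setminus(T_1\cup T_2)$, which contains $j$. Define
\[
\Omega(w)=\chi(\iota_{T_1}w_{T_1})\,\chi(\iota_{T_2}w_{T_2})\prod_{i\in J}\lambda(w_i).
\]
Then $\|\Omega\|_\infty\le\|\Omega\|_A\le\exp(L^{O(1)})$. The coordinates $(w_i)_{i\in J}$ of a uniform point of $H_{\mathbf P}$ are independent and uniform. Conditioning on them gives
\[
\E_{w\in H_{\mathbf P}}\Omega(w)\prod_i\mu^\flat(w_i)=\alpha^{2r}b^{2n'}\,\E_{w\in G^J}\,M_{T_1}*M_{T_2}\Big(-\sum_{i\in J}\pi_iw_i\Big)\prod_{i\in J}\mu^\flat(w_i)\lambda(w_i).
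\]
Since $\|M_{T_1}*M_{T_2}\|_A\le\exp(L^{O(1)})$, we may replace $\mu^\flat$ by $\mu$ on the right. Apply \eqref{mainterm}, and apply \eqref{flat} in the variable $w_j$. For small $\eta$, the right side is then at least
\[
\tfrac12\,\alpha^{2r}b^{n+2n'}(\E\mu\lambda)^{\#J}\ge\exp(-L^{O(1)}).
\]

Finally, expand $\Omega$ in characters. The operation $\flat$ commutes with multiplication by a character. So Theorem \ref{formula}, applied to the functions $1_A\,e_N(\xi_i\cdot\gamma)$, gives
\[
\E_{x,y}\,\Omega\big(\gamma(z_0),\dots,\gamma(z_k)\big)\prod_i1_A(z_i)=\E_{w\in H_{\mathbf P}}\Omega(w)\prod_i\mu^\flat(w_i)+O(N^{-c}\|\Omega\|_A).
\]
Dividing by $\|\Omega\|_\infty$ proves the counting statement. Only $O(1)$ values of $y$ make two terms coincide, so the density bound follows. This proves Theorem \ref{main}. \qed

\section{Four-term progressions}

We prove Theorem \ref{four}. By Theorem \ref{main} we may assume that $r=2$. After a shift of $x$, we then have $P_i=a_iP$ for a polynomial $P$ and distinct integers $a_i$. The reduction of this case to a linear problem is known (compare \cite{Kuc21a,AS25}), and we include the short argument.

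Let $\rho(h)=\#\{y:P(y)=h\}$. The count is $\E_{x,h}\,\rho(h)\prod_i1_A(x+a_ih)$. We claim that $\|\rho-1\|_{U^4}\ll N^{-c}$.

For all but $O(N^3)$ tuples $h\in\F^4$, the polynomials $P-\omega\cdot h$ with $\omega\in\{0,1\}^4$ have pairwise disjoint sets of finite critical values. The splitting fields of $P(y)-\omega\cdot h-x$ over $\overline\F(x)$ are then linearly disjoint. Indeed, the intersection of one of them with the compositum of the others is tame and unramified away from infinity, and hence trivial.

So for each nonempty $S\subseteq\{0,1\}^4$, the curve defined by $P(y_\omega)=x+\omega\cdot h$ for $\omega\in S$ is absolutely irreducible. By Weil's theorem it has $N+O(N^{1/2})$ points. Thus $\E_x\prod_{\omega\in S}\rho(x+\omega\cdot h)=1+O(N^{-1/2})$. Expanding the Gowers norm proves the claim.

By the generalized von Neumann inequality, the count equals $\E_{x,h}\prod_i1_A(x+a_ih)+O(N^{-c})$. The theorem of \cite{OAI26} states that, for each $m\ge3$, a subset of $\{1,\dots,M\}$ without nontrivial $m$-term arithmetic progressions has size $O_m(M\exp(-c_m\log^{\varepsilon_m}M))$, where $c_m,\varepsilon_m>0$. By Varnavides's averaging argument \cite{Var59}, the linear count is therefore at least $\exp(-O(\log^{O(1)}(2/\delta)))$. This proves Theorem \ref{four}. \qed

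\appendix
\section{Auxiliary lemmas on spread sets}

The arguments in this appendix follow Kelley and Meka \cite{KM23} and Bloom and Sisask \cite{BS23}. Bounds on rectangles are used in a similar way by Kelley, Lovett and Meka \cite{KLM24}. Constants may depend on $\eta$.

\begin{proof}[Proof of Lemma \ref{piece}]
By \eqref{upperden}, $\operatorname{den}(U,B)\ge e^{-L}$. Let $C$ be a large constant. As long as some $(M+C)$-refinement increases $\operatorname{den}(U,\cdot)$ by a factor greater than $1+\eta/3$, pass to it. After $O(L)$ steps we reach a Bohr set $B^*$ such that $U$ is $(\beta,B^*,M+C)$-spread, with $\beta=(1+\eta/3)\operatorname{den}(U,B^*)$.

Take a regular $E=B^*_\tau$ with $\tau\in[1/2,1]$. Take $B'=E_{c/\operatorname{rank}(E)}$, with $c$ so small that $|E^t+B'^t|\le(1+\eta/3)|E^t|$. On some translate of $E^t$, the set $U$ has relative density at least $\operatorname{den}(U,B^*)$. Let $U'$ be the intersection of $U$ with that translate.
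\end{proof}

We use the following case of the almost-periodicity theorem of Schoen and Sisask.

\begin{lemma}[{\cite[Theorem 5.4]{SS16}}]\label{periods}
Let $\varepsilon>0$ and $L\ge2$. Let $U,V,\Sigma\subseteq G$ be nonempty, with $|V+B^t|\le e^L|V|$ and $|U|\le|\Sigma|\le e^L|U|$. There is an $O_\varepsilon(L^4)$-refinement $B'$ of $B$ such that the function
\[
z\mapsto\E_{u\in U,\,v\in V}1_\Sigma(z+u-v)
\]
changes by at most $\varepsilon$ under translation by any element of $B'^t$.
\end{lemma}

The cited theorem is applied to a regular Bohr subset of $B^t$ in $G$. It adds $O_\varepsilon(L^4)$ characters of $G$ and shrinks the radius by a factor $O_\varepsilon(d^2e^{O(L)})$, where $d$ is the rank of $B$. Adding all the coordinates of the new characters to the frequency set of $B$ gives the form stated above.

\begin{lemma}[Sifting]\label{sift}
There is $C=C(\eta)$ with the following property. Let $p\ge C$ be an integer, and let $A\subseteq G$ be $(\alpha,B,C(pL)^4)$-spread, where $\alpha\ge e^{-L}$. If $S$ is nonempty and $|S+B^t|\le2|S|$, then
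\[
\E_{s,s'\in S}|(A+s)\cap(A+s')|^p\le\big((1+\eta)\alpha|A|\big)^p.
\]
\end{lemma}

\begin{proof}
Suppose not, and put $f(z)=|A\cap(A+z)|/|A|$. By regularity we can choose $O(1)$-refinements $E_1,E_2,E_3$ of $B$ such that the sets $S_i=E_i^t$ satisfy
\[
S_1-S_2\subseteq B^t,\qquad|S_1-S_2|\le2|S_1|,\qquad|S_2+S_3|\le2|S_2|.
\]
Since $u_S\le2u_{S+B^t}*u_{S_1}*u_{S_2}$, there is $x$ with
\[
\beta:=\E_{u\in S_1,\,v\in S_2}f(x+u-v)^p\ge\tfrac12\big((1+\eta)\alpha\big)^p.
\]
Let $\Sigma=\{z\in S_1-S_2:f(x+z)\ge(1+\eta/2)\alpha\}$. For $y\in G^p$ put
\[
U_y=\{u\in S_1:x+u+y_i\in A\text{ for all }i\},\qquad V_y=\{v\in S_2:v+y_i\in A\text{ for all }i\}.
\]
Let $a_y$ and $a'_y$ be the relative densities of these sets. Let $b_y$ be the proportion of pairs $(u,v)\in S_1\times S_2$ that lie in $U_y\times V_y$ and have $u-v\notin\Sigma$.

We have $\E_y1_{U_y}(u)1_{V_y}(v)=|A|^pf(x+u-v)^p$. Hence, for large $p$,
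\[
\E a_y=\E a_y'=|A|^p,\qquad\E a_ya'_y=\beta|A|^p,\qquad\E b_y\le\frac{\eta\beta}{40}|A|^p.
\]
So there is $y$ with $a_ya_y'>(10/\eta)b_y+(\beta/4)(a_y+a_y')$. For this $y$ we have $a_y,a_y'\ge\beta/4\ge e^{-O(pL)}$, and a proportion at least $1-\eta/10$ of the pairs in $U_y\times V_y$ have difference in $\Sigma$. By discarding those elements of $U_y$ for which this proportion is smallest, we may also assume that $|U_y|\le|\Sigma|\le e^{O(pL)}|U_y|$.

Apply Lemma \ref{periods} with the Bohr set $E_3$ and $\varepsilon=\eta/10$. For all $z\in B'^t$ we obtain
\[
\E_{u\in U_y,\,v\in V_y}f(x+z+u-v)\ge(1-\eta/5)(1+\eta/2)\alpha>\alpha.
\]
By spreadness, there is a probability density $\varpi$ on $B'^t$ with $1_A*\varpi\le\alpha$. Then $f*\varpi\le\alpha$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rectangle}]
Suppose that the conclusion fails. Let $V_0$ be the set of $v\in V$ with $\E_{u\in U}1_A(u+v)\ge(1+\eta/2)\alpha$. Then $|V_0|\ge\eta\alpha|V|/2$. Put $\eta'=\eta/10$, and let $p$ be an integer that is a large constant multiple of $L$.

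Apply Lemma \ref{piece} to $V_0$, with $\eta'$ and with $M$ a large multiple of $(pL)^4$, to obtain $V'$, $\beta$ and $B'$. Put $f(z)=\E_{v\in V'}1_A(z+v)$, so that $\E_{u\in U}f(u)\ge(1+\eta/2)\alpha$. By regularity there are a set $S$ and an $O(1)$-refinement $B''$ of $B'$ with
\[
|S+B''^t|\le2|S|,\qquad S-S+B''^t\subseteq B'^t.
\]

Fix $x$, and let $A'=A\cap(x+V'+S-S)$. By \eqref{upperden},
\[
|A'|\le\alpha|V'+B'^t|\le(1+\eta')\,\alpha|V'|/\beta.
\]
For $s,s'\in S$ we have $|V'|\,f(x+s-s')=|(A'-x-s)\cap(V'-s')|$. Apply \eqref{tensor}, and then apply Lemma \ref{sift} to $A'$ and to $V'$, with the Bohr set $B''$ and with $\eta'$. This gives
\[
\big(\E_{s,s'\in S}f(x+s-s')^p\big)^{1/p}\le(1+\eta')\frac{(\alpha|A'|\cdot\beta|V'|)^{1/2}}{|V'|}\le(1+\eta/4)\alpha.
\]
Summing the $p$-th powers over $x\in U+B^t$, we obtain
\[
|U|\,(1+\eta/2)^p\le|U+B^t|\,(1+\eta/4)^p.
\]
For our choice of $p$ this contradicts $|U|\ge e^{-L}|U+B^t|$.
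\end{proof}

\begin{thebibliography}{99}
\bibitem{AS25} D. Altman and M. Sawhney, \emph{On polynomial progressions via transference}, arXiv:2506.13010.
\bibitem{Beh46} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Natl. Acad. Sci. USA 32 (1946), 331--332.
\bibitem{BS23} T. F. Bloom and O. Sisask, \emph{The Kelley--Meka bounds for sets free of three-term arithmetic progressions}, Essent. Number Theory 2 (2023), 15--44.
\bibitem{BC17} J. Bourgain and M.-C. Chang, \emph{Nonlinear Roth type theorems in finite fields}, Israel J. Math. 221 (2017), 853--867.
\bibitem{BGS26} B. Bychawski, B. G\l owacki and I. Spyrydonov, \emph{Further bounds in the polynomial Szemer\'edi theorem}, arXiv:2610.12032.
\bibitem{CFZ15} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015), 733--762.
\bibitem{Gow01} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001), 465--588.
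\bibitem{KLM24} Z. Kelley, S. Lovett and R. Meka, \emph{Explicit separations between randomized and deterministic number-on-forehead communication}, STOC 2024.
\bibitem{KM23} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, FOCS 2023, 933--973.
\bibitem{Kuc21a} B. Kuca, \emph{Further bounds in the polynomial Szemer\'edi theorem over finite fields}, Acta Arith. 198 (2021).
\bibitem{Kuc21b} B. Kuca, \emph{True complexity of polynomial progressions in finite fields}, Proc. Edinb. Math. Soc. 64 (2021).
\bibitem{Len22} J. Leng, \emph{A quantitative bound for Szemer\'edi's theorem for a complexity one polynomial progression over $\Z/N\Z$}, Discrete Anal. (2024).
\bibitem{Len23} J. Leng, \emph{Efficient equidistribution of periodic nilsequences and applications}, arXiv preprint (2023).
\bibitem{OAI26} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions}, preprint (2026), \url{github.com/openai/math}.
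\bibitem{Pel19} S. Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. 168 (2019), 749--774.
\bibitem{PP24} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).
\bibitem{Rot54} K. F. Roth, \emph{On certain sets of integers (II)}, J. London Math. Soc. 29 (1954), 20--26.
\bibitem{SS16} T. Schoen and O. Sisask, \emph{Roth's theorem for four variables and additive structures in sums of sparse sets}, Forum Math. Sigma 4 (2016), e5.
\bibitem{TV06} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.
\bibitem{Var59} P. Varnavides, \emph{On certain sets of positive density}, J. London Math. Soc. 34 (1959), 358--360.
\end{thebibliography}

\end{document}
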